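\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\H{\mathbb H}
\def\G{\mathcal G}
\def\area{\mathrm{area}}
\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\title[Least areas determine nearly hyperbolic metrics]{Least areas determine nearly hyperbolic metrics on closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every metric close to the hyperbolic metric of a closed three-manifold is determined, among all Riemannian metrics, by the least areas of its essential surfaces.

We show that the areas determine the decay of the Green function of the Jacobi operator on closed minimal surfaces, and we solve the resulting inverse problem for Schr\"odinger operators.
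\end{abstract}

\maketitle

\section{Introduction}

Let $M=\H^3/\Gamma$ be a closed oriented hyperbolic three-manifold, with hyperbolic metric $\overline g$.

For $\eta>0$, let $\mathcal S_\eta(M)$ be the set of homotopy classes of closed essential surfaces whose limit set is a $(1+\eta)$-quasi-circle. Kahn and Markovic \cite{KM1} proved that it is never empty. If $g$ is a Riemannian metric on $M$, we write $\area_g(\Pi)$ for the least area of a surface in the class $\Pi$. The function $\Pi\mapsto\area_g(\Pi)$ is the \emph{marked area spectrum} of $g$. The minimal surface entropy of Calegari, Marques and Neves \cite{CMN} measures its growth.

Among negatively curved metrics, the marked length spectrum determines the metric of a surface \cite{Cr,Ot1} and every locally symmetric metric \cite{BCG,Ha}, and it determines any metric locally \cite{GL}. It is natural to ask the same of areas. Marques and Neves \cite{MN} showed that, in negative curvature, $\pi\,\area_g(\Pi)$ is at least the intersection number of $\Pi$ with the Liouville current of $g$. On surfaces the corresponding relation for lengths is an identity, and Otal's proof starts from it. In dimension three equality forces $\Pi$ to contain a totally geodesic surface, so the areas do not give the Liouville current directly. The rigidity theorems of \cite{CMN,LN,ALS} compare $g$ with $\overline g$ under a one-sided curvature bound (see the discussion in \cite{ALLS}).

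In this paper we obtain rigidity for an open set of metrics, with no hypothesis on the competitor. All metrics are smooth. We prove:

\begin{thm}\label{main}
The metric $\overline g$ has a neighborhood $\mathcal U$ in the smooth topology with the following property. Let $g_0\in\mathcal U$, and let $g$ be any Riemannian metric on $M$. Suppose that, for some $\eta_*>0$,
\begin{equation}\label{hyp}
\area_g(\Pi)=\area_{g_0}(\Pi)\quad\text{for every }\Pi\in\mathcal S_{\eta_*}(M).
\end{equation}
Then there is an isometry $(M,g_0)\to(M,g)$ homotopic to the identity.
\end{thm}

A priori the least area surfaces of $g$ could be degenerate, could fail to be unique, and could miss an open subset of $M$. We make no claim about metrics $g_0$ far from $\overline g$.

\begin{cor}
A Riemannian metric on $M$ with the marked area spectrum of $\overline g$ is hyperbolic.
\end{cor}

\subsection{Method}
We describe the main ingredients of the proof.\medskip

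\noindent{\bf Schr\"odinger operators.} Let $L=-\Delta+V$ be an operator with smooth potential and positive first eigenvalue on a closed surface $\Sigma$ of genus at least two. Let $\G$ be its Green function on the universal cover. The \emph{Green period} of $\beta\in\pi_1(\Sigma)\setminus\{1\}$ is
$$\ell(\beta)=-\lim_{n\to\infty}\frac1n\log\G(o,\beta^no).$$
It depends only on the conformal structure and on the two-form $V\,dA$. The converse also holds.

\begin{thm}\label{inverse}
Let $L_1,L_2$ be such operators on oriented surfaces $\Sigma_1,\Sigma_2$, and let $h:\Sigma_1\to\Sigma_2$ be an orientation-preserving homeomorphism. Suppose $\ell_1(\beta)=\ell_2(h_*\beta)$ for every $\beta$ that has nonzero geometric intersection with a fixed nontrivial closed curve. Then $h$ is homotopic to a conformal diffeomorphism $\psi$ with $\psi^*(V_2\,dA_2)=V_1\,dA_1$.
\end{thm}

The proof is in Section \ref{s.inverse}. The periods determine the Na\"im kernel by a cross-ratio formula in the manner of \cite{Ot2,Le}. We show that this kernel determines the determinant of $L$ twisted by complex characters. We then let the character tend to infinity. In that limit we use oscillatory integrals with critical points, as Bukhgeim \cite{Bu} and Guillarmou--Tzou \cite{GT} did for the Calder\'on problem.\medskip

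\noindent{\bf From areas to isometries.} We briefly sketch the proof of Theorem \ref{main}. Take a nearly geodesic surface $S$, cut it along a closed geodesic, arrange $m$ copies in a chain, and close the chain with a slightly bent piece. Such bent surfaces were used for counting in \cite{KM2}. The least area is $m\,\area_g(S)+b_m$. In Section \ref{s.chains} we prove that $b_m$ converges at a rate given by the Jacobi operator of a least area surface in the class of $S$. The argument is modeled on the crossing lemma of Aubry--Mather theory \cite{Ba}. Finite covers of $S$ then give the Green periods, and Theorem \ref{inverse} shows that the Jacobi operators for $g$ and $g_0$ agree.

In Section \ref{s.cong} we differentiate this statement along the chains. It follows that corresponding least area surfaces have the same first and second fundamental forms and the same ambient curvature. In Section \ref{s.main} we rotate the surfaces about a closed geodesic and patch these identifications into an isometry.\medskip

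\noindent{\bf Manifolds with boundary.} The analogous problem for compact minimal surfaces with boundary was studied by Alexakis--Balehowsky--Nachman \cite{ABN}, C\^arstea--Lassas--Liimatainen--Tzou \cite{CLLT1,CLLT2} and Alvarez--Lefeuvre--Lowe--Smith \cite{ALLS}. The plan of first recovering the Jacobi operator and then linearizing again comes from \cite{ABN,CLLT1}. There the boundary curve can be varied smoothly, whereas our data are indexed by a countable set.

\section{Preliminaries}

Surfaces are connected and oriented, and their unit normals point \emph{up}. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Nearly geodesic surfaces}

A closed immersed surface $S$ in $M$ is \emph{$\eta$-flat} if its principal curvatures for $\overline g$ are at most $\eta$ in absolute value. For small $\eta$ the following facts are standard \cite{Ep,Uh}. The surface is essential, and if $G<\Gamma$ is its group then the normal exponential map identifies $\H^3/G$ with $S\times\R$. The limit set $\Lambda(G)$ is a $(1+C\eta)$-quasi-circle. Seen from any point of the lift of $S$, that is, in the visual metric of that point, it is $C\eta$-close to the circle that bounds the tangent plane. Conversely, every class in $\mathcal S_\eta(M)$ contains a $C\eta$-flat surface \cite{Se}. The component of $S^2\setminus\Lambda(G)$ below the lift is its \emph{lower disk}.

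\begin{prop}\label{fan}
For every $\varepsilon>0$ there are $\gamma\in\Gamma$, with axis $\tilde\gamma$, and a unit normal field $n$ along $\tilde\gamma$ with the following property. For every $\theta\in\R$, some $\varepsilon$-flat surface $S_\theta$ has a $\gamma$-invariant lift that contains $\tilde\gamma$ and whose normal along $\tilde\gamma$ is within $\varepsilon$ of $R_\theta n$. Here $R_\theta$ is the rotation about $\tilde\gamma$.
\end{prop}

We call the family $\{S_\theta\}$ a \emph{fan}.

\begin{proof}
We use two results of \cite{KM1}. By Theorem 2.1 there, a viable representation of a closed surface group whose reduced Fenchel--Nielsen coordinates satisfy
\begin{equation}\label{good}
|\mathbf{hl}-R/2|<\varepsilon',\qquad |s-1|<\varepsilon'/R,
\end{equation}
with $R$ large, is $K$-quasi-Fuchsian, where $K\to1$ as $\varepsilon'\to0$. By Section 3 there, $M$ contains a finite union of closed surfaces satisfying \eqref{good} in which each pair of pants occurs with both orientations, and in which the feet on each cuff $\gamma$ are $\varepsilon'/R$-dense in the torus $N^1(\sqrt\gamma)$.

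Fix a cuff $\gamma$ and a pair of pants on its left. For each $\theta$, choose a pair of pants on the left of $\gamma$ whose foot is within $\varepsilon'/R$ of the first foot rotated by $\theta$. Let $G_\theta\ni\gamma$ be the group of the surface that contains it.

Cut the surfaces of $G_0$ and $R_{-\theta}G_\theta R_\theta$ along $\gamma$ and glue them crosswise. The result satisfies \eqref{good} with $3\varepsilon'$. Do this in covers to which the pants lift and whose dual graphs have girth tending to infinity. In the limit, the left arc of $\Lambda(G_0)$ and the right arc of $R_{-\theta}\Lambda(G_\theta)$ form a quasi-circle with constant close to $1$. Seen from any point of $\tilde\gamma$, each of these three quasi-circles is close to a round circle through the ends of $\tilde\gamma$, and such a circle is determined by either of its arcs. So $\Lambda(G_\theta)$ is close to $R_\theta\Lambda(G_0)$ from every point of $\tilde\gamma$. Take nearly geodesic representatives, pass to covers in which $\gamma$ has an embedded collar, and perturb them to contain $\gamma$.
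\end{proof}

\subsection{Surgery}\label{s.surgery}

Fix a fan, and let $\eta\geq\varepsilon$. A surface is \emph{$\eta$-admissible of type $\theta$} if it is $\eta$-flat and has a $\gamma$-invariant lift that contains $\tilde\gamma$, with normal within $\eta$ of $R_\theta n$ along $\tilde\gamma$. It is \emph{prepared} if $\gamma$ is a simple nonseparating curve on it whose distinct lifts are at least $10\log(1/\eta)$ apart. Prepared finite covers exist by Scott's theorem \cite{Sco} (see the proof of Proposition \ref{periods}). Cutting a prepared surface along $\gamma$ gives a \emph{piece}. We write $Q_\theta$ for a piece obtained from a cover of $S_\theta$.

Take a cyclic sequence of $\eta$-admissible pieces whose consecutive types differ by at most $\vartheta$. Glue each piece to the next along $\gamma$, and interpolate within distance one of the junctions. This \emph{concatenation} is a closed $C(\eta+\vartheta)$-admissible surface. We orient the angles so that a decrease of type bends the surface down.

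The ends of a lifted junction cut the limit set of a concatenation into two arcs. A ray that leaves the junction runs for a time $10\log(1/\eta)$ in the adjacent piece and is a quasi-geodesic afterwards. Therefore:
\begin{itemize}
\item[($*$)] each arc makes an angle at most $C\eta$ with the tangent half-planes, along the junction, of the piece on its side.
\end{itemize}

\subsection{Least area surfaces}

Let $g$ be any metric on $M$, and let $S$ be a quasi-Fuchsian surface with group $G$. Its class contains least area surfaces \cite{SY}. By \cite{FHS}, they are embedded in $\H^3/G$, any two are disjoint or equal there, their finite covers have least area, and their lifts to $\H^3$ are least area planes. These planes have uniformly bounded curvature \cite{Sch}. They lie within a distance of the convex hull of $\Lambda(G)$ that depends only on $g$ \cite[Section 3]{Ga}.

Hence there is a lowest least area surface. We denote it, and its lift, by $\Sigma_g(S)$. The lift does not change if $G$ is replaced by a subgroup of finite index. With $N$ the normal and $A$ the shape operator, its Jacobi operator is
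$$L=-\Delta+V,\qquad V=-\mathrm{Ric}(N,N)-|A|^2 .$$

The next lemma is an instance of the exchange principle of \cite{MY,FHS}.

\begin{lemm}\label{order}
Suppose the lower disk of $G'$ is strictly contained in that of $G$. Then every least area plane $\Sigma'$ of $G'$ lies strictly below every least area plane $\Sigma$ of $G$.
\end{lemm}

\begin{proof}
By the maximum principle it suffices to show that the region $U$ above $\Sigma$ and below $\Sigma'$ is empty. Suppose not. Tangencies are treated by the usual perturbation \cite{MY,FHS}, so assume that the planes are transverse.

Since the disks are nested, $U$ lies within bounded distance of both planes. So $H=G\cap G'$ acts cocompactly on $\overline U$. Write $\partial U=F\cup F'$ with $F\subset\Sigma$ and $F'\subset\Sigma'$. By \cite{Sco}, we may pass to finite covers in which $F/H$ and $F'/H$ embed in the closed surfaces. Exchange these two subsurfaces.

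The new surfaces lift to $\H^3/G$ and $\H^3/G'$, and are homologous there to the old ones. They contain no spheres, because least area planes do not meet in closed curves. So neither Euler characteristic increases. Their sum is unchanged, so each new surface has a component of the old genus and degree one, which is homotopic to the old surface. Rounding the corners decreases the total area, a contradiction.
\end{proof}

\begin{lemm}\label{near}
Given $\tau>0$, there are $\eta_0>0$ and a neighborhood $\mathcal U$ of $\overline g$ such that, for $g_0\in\mathcal U$, the least area planes of $\eta_0$-flat surfaces satisfy $\|A\|_{C^2}+\|V-2\|_{C^2}\leq\tau$. If $\tau$ is small, then for any two such planes, or limits of them:
\begin{itemize}
\item[(i)] if their limit sets are $\rho$-close seen from a point $x$ of one of them, the planes are $C\rho^{0.9}$-close in $C^3$ near $x$;
\item[(ii)] if they bound distinct tangent round circles, they are disjoint;
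\item[(iii)] the Green function of $L$ on either plane is at most $Ce^{-1.5d}$ at distance $d\geq1$.
\end{itemize}
\end{lemm}

\begin{proof}
In $S\times\R$ the level sets are convex outside a thin neighborhood of $S$, so the least area surfaces lie in that neighborhood. Curvature estimates give the first assertion.

Let $d$ be the signed distance to one plane, restricted to the other. For $0\leq d\leq1$, the level sets of the distance have principal curvatures $\tanh d+O(\tau)$ and mean curvature $2\tanh d+O(\tau d)$. Hence $f=\sinh d+C\tau\sinh^2d$ satisfies $\Delta f\geq(2-C'\tau)f$ there. Compare $f$ with $\cosh^{0.96}r$, where $r$ is the intrinsic distance to $x$. If $d\leq1$ for $r\leq R$, we get $d(x)\leq Ce^{-0.96R}$.

In (i) we may take $R=0.99\log(1/\rho)-C$. In (ii) we may let $R\to\infty$ and apply the strong maximum principle. For (iii), $\cosh^{-1.6}r$ is a supersolution.
\end{proof}

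We fix a small $\tau$ and the corresponding $\mathcal U$. This is the neighborhood of Theorem \ref{main}.

\subsection{Green functions}

Let $L$ be as in Theorem \ref{inverse}. By conformal invariance we may take the universal cover to be $\H^2$. The following facts come from coercivity and the work of Ancona \cite{An}. We disregard pairs of points at distance less than one.
\begin{itemize}
\item[(G1)] $\G(x,y)\leq Ce^{-cd(x,y)}$, the function $\G(o,\cdot)$ is in $H^1$ away from $o$, and $\sum_{h\neq1}\G(x,hx)<\infty$.
\item[(G2)] If $w$ is within bounded distance of the segment $[x,y]$, then $\G(x,y)$ is comparable to $\G(x,w)\G(w,y)$.
\item[(G3)] For $\xi\in S^1$, the limit $k_\xi=\lim_{x\to\xi}\G(x,\cdot)/\G(x,o)$ exists and is continuous in $\xi$. It tends to infinity along the ray to $\xi$, and to zero at the other points of $S^1$.
\item[(G4)] A solution on a half-plane that is bounded by $1$ and tends to zero on the ideal arc is at most $C\G(o,\cdot)$ on each smaller half-plane.
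\end{itemize}
We say that a solution \emph{vanishes} on an open arc if it tends to zero there.

\section{Areas of long chains}\label{s.chains}

Let $g$ be any metric. Let $S$ be a prepared $\eta$-admissible surface of type $\theta$, with group $G$ and piece $P$. Put $\Sigma=\Sigma_g(S)$ and $a=\area_g(S)$.

Intersection with $\gamma$ defines a homomorphism $\omega:G\to\Z$. The associated cyclic cover of $S$ is a chain of copies of $P$ separated by curves $\gamma_j$. For $J=[j,k]$, let $P_J$ be the part between $\gamma_j$ and $\gamma_k$. Let $\hat\Sigma$ be the corresponding cover of $\Sigma$, with deck transformation $z$. Its points have a \emph{level} $j$, given by the projection $S\times\R\to S$. Fix a point $o$ of level $0$.

Since $\Sigma$ is stable, there are $\kappa\geq0$ and positive Jacobi fields $\phi_\pm$ on $\hat\Sigma$ with $\phi_\pm\circ z=e^{\pm\kappa}\phi_\pm$, such that every positive Jacobi field on $\hat\Sigma$ is a nonnegative combination of them \cite{LP}. Moreover $\kappa=0$ exactly when the first eigenvalue of $L$ is zero, and then $\phi_+=\phi_-$.

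Fix a small $\vartheta\geq C_0\eta$, where $C_0$ is large compared with the constant in ($*$). A \emph{$J$-surface} is a concatenation of $\eta$-admissible pieces that contains $P_J$, preceded by a piece of type $\theta+\vartheta$ and followed by one of type $\theta-\vartheta$. Consecutive types must differ by at most $3\vartheta$. The basic example is the $[0,m]$-surface
$$T_m=Q_{\theta+\vartheta}\,P^m\,Q_{\theta-\vartheta}.$$
Set $a_m=\area_g(T_m)$ and $b_m=a_m-ma$. A chain of copies of $\Sigma$, closed with a fixed piece, shows that $b_m$ is bounded above.

\begin{lemm}\label{graph}
For every $\tau'>0$ there is $N$ such that each least area surface of each $[j,k]$-surface contains the normal graph of a function $-u<0$ over the levels $[j+N,k-N]$ of $\hat\Sigma$, with $\|u\|_{C^2}\leq\tau'$.
\end{lemm}

\begin{proof}
Lift a $J$-surface so that it shares with the lift of $S$ a component $\tilde P_J$ of the preimage of $P_J$. These components form a $G$-invariant family that is directed by inclusion and exhausts the lift of $S$.

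By ($*$), behind each side of $\tilde P_J$ the limit set bends down by an angle $\vartheta+O(\eta)$. If $\tilde P_J$ lies in the interior of $\tilde P_{J'}$, then the limit set of a $J'$-surface is straight along that side, up to $O(\eta)$. So the lower disks increase with $\tilde P_J$ and are contained in that of $G$. By Lemma \ref{order}, the least area planes $\Sigma_J$ increase with $\tilde P_J$ and lie strictly below $\Sigma$.

Let $\Omega$ be the union of the open regions below these planes. It is $G$-invariant. As $\tilde P_J$ exhausts, $\Sigma_J$ converges to $\partial\Omega$, which is a minimal lamination within bounded distance of $\Sigma$. Away from its ends, $P_{[0,m]}\times\R$ embeds in $T_m\times\R$. Lower semicontinuity of area, applied to each level, gives
$$\area_g(\partial\Omega/G)\leq\liminf a_m/m\leq a.$$
So $\partial\Omega/G$ is a finite union of closed surfaces. They are incompressible and not spheres, because they are limits of least area planes, in which a curve of bounded length bounds a disk of bounded area. Each is therefore homotopic to $S$ and has area at least $a$. Hence $\partial\Omega/G$ is a single least area surface. It is not above $\Sigma$, so it equals $\Sigma$.

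Thus, far from the ends of $J$, the quotient of $\Sigma_J$ near $\Sigma$ is a nonempty union of graphs. There is only one graph, since $P$ contains two curves that cross essentially and two disjoint subsurfaces cannot both carry them.
\end{proof}

The function $u$ solves a linear equation whose coefficients are close to those of $L$. By Harnack's inequality and elliptic estimates, $u$ and its derivatives are bounded on level $i$ by a constant times $s_i=u(z^io)$. Far from the ends of $J$, the function $u/s_i$ is close to a positive Jacobi field, so $s_{i+1}+s_{i-1}=(2\cosh\kappa+o(1))s_i$. The maximum principle for this recurrence gives, for every $\kappa'<\kappa$,
\begin{equation}\label{decay}
s_i\leq C_{S,\kappa'}\big(e^{-\kappa'(i-j)}+e^{-\kappa'(k-i)}\big).
\end{equation}

Let $u_m$ be the function given by $\Sigma_g(T_m)$. Along a subsequence, $u_m\to u^L$ on the levels $\geq N$ and $u_m\circ z^m\to u^R$ on the levels $\leq-N$.

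\begin{lemm}\label{tail}
The function $u^L$ is positive and tends to zero at infinity. After normalization, $u^L\circ z^i$ converges to $\phi_-$ as $i\to\infty$. The difference $\delta^L=u^L-u^L\circ z$ is positive, and $\delta^L(z^io)=e^{-\kappa i+o(i)}$. The symmetric statements hold for $u^R$.
\end{lemm}

\begin{proof}
If $u^L\equiv0$, then by unique continuation a limit of the planes $\Sigma_g(T_m)$ would contain $\Sigma$. This is impossible, because these planes stay within bounded distance of the convex hulls of limit sets that are bent at $\gamma_0$. So $u^L>0$, and it tends to zero by Lemma \ref{graph}.

For $m'\geq m+2$, the nesting $[0,m]\subset(-1,m'-1)$ gives $u_{m'}\circ z<u_m$. Hence $\delta^L\geq0$, and $\delta^L>0$ by the strong maximum principle. Every normalized limit of $u^L\circ z^i$ is a positive Jacobi field that does not increase under $z$, so it is $\phi_-$. This gives the rate of $\delta^L$ when $\kappa>0$. When $\kappa=0$, every normalized limit of $\delta^L\circ z^i$ is a positive Jacobi field and hence periodic, which again gives the rate.
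\end{proof}

\begin{prop}\label{rate}
If $b=\limsup b_m$, then $b-b_m=e^{-\kappa m+o(m)}$.
\end{prop}

\begin{proof}
For the upper bound we may assume $\kappa>0$, since $b_m\geq-ma$. Cut off $u_m$ to zero near the middle level and insert a copy of $\Sigma$ cut along $\gamma$. The graph is minimal, so the cost of the cutoff is quadratic in $u_m$. By \eqref{decay}, $b_{m+1}\leq b_m+e^{-\kappa m+o(m)}$. Summing gives the upper bound.

For the lower bound, form $u^L$ and $u^R$ along a sequence $m_i$ with $b_{m_i}\to b$. Fix a large $m$, and put $d=u^L-u^R\circ z^{-m}$ on the levels $[N,m-N]$. This function is positive near the left end and negative near the right end. Let $x_m$ be a zero of $d$, of level $j_m$. Both $j_m$ and $m-j_m$ tend to infinity with $m$.

Let $\rho_m$ be the supremum of $|d|$ over the levels $[j_m-2,j_m+2]$. The difference $d-d\circ z$ is the sum of $\delta^L$ and a translate of its analogue for $u^R$. Both terms are positive and satisfy Harnack's inequality. By Lemma \ref{tail},
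$$\rho_m\geq e^{-\kappa m/2-o(m)},$$
and $d/\rho_m$ is bounded on sets at bounded distance from $x_m$. After translation it subconverges to a nonzero Jacobi field $f$ with a zero, so $f$ changes sign.

Let $w=\max(u^L,u^R\circ z^{-m})$, and let $\varphi\geq0$ be a test function. Replacing $w$ by $w+\rho_m\varphi$ changes the area by
$$\rho_m^2\Big(-\int_{\{f=0\}}|\nabla f|\varphi+\frac12\int\varphi L\varphi+o(1)\Big).$$
So a compactly supported change of $w$ lowers the area by at least $c\rho_m^2$.

Now consider, on the same levels, $u'=u_{m_i}$ and $u''=u_{m_i}\circ z^{m_i-m}$. They describe the two ends of the chain in $\Sigma_g(T_{m_i})$. The graph of $\max(u',u'')$, together with the part of that surface outside the chain, is a surface in the class of $T_m$. The graph of $\min(u',u'')$, together with the middle of the chain, is a surface in the class of the $(m_i-m)$-fold cyclic cover of $S$. The total area is unchanged, so
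$$a_{m_i}\geq a_m+(m_i-m)a+c\rho_m^2-o(1)\quad\text{as }i\to\infty.$$
Thus $b-b_m\geq c\rho_m^2$.
\end{proof}

From now on, whenever two metrics are considered, $g_1=g$ and $g_2=g_0$ are as in Theorem \ref{main}. All admissible surfaces are taken so flat that \eqref{hyp} and Lemma \ref{near} apply to them and to the concatenations we form. We iterate the construction of chains a bounded number of times, so this is a single smallness condition on $\eta$.

\begin{prop}\label{periods}
Let $S$ be admissible. The Jacobi operators of $\Sigma_{g_1}(S)$ and $\Sigma_{g_2}(S)$ have positive first eigenvalue. They have the same Green period for every $\beta\in G$ that crosses $\gamma$.
\end{prop}

\begin{proof}
By \eqref{hyp} and Proposition \ref{rate}, the two metrics give the same $\kappa$ for every prepared cover of $S$. For $g_2$ we have $V>0$, so $\kappa>0$. This proves the first assertion.

Conjugate $\beta$ so that its axis crosses that of $\gamma$. Then $F_n=\langle\gamma,\beta^n\rangle$ is the group of a one-holed torus on which the two generators cross once. By \cite{Sco} there are subgroups $G_{n,p}$ of finite index, decreasing to $F_n$ as $p\to\infty$, in whose surfaces this torus embeds. These surfaces are prepared when $n$, and then $p$, is large. We may assume $\omega(\beta^n)=1$. It suffices to show, for either metric and for $p$ large in terms of $n$, that
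\begin{equation}\label{kappa}
\kappa(G_{n,p})=n\,\ell(\beta)+o(n).
\end{equation}

Normalize $\phi_-(o)=1$, with $o$ on $\gamma_0$. Since $\phi_-\geq c\,\G(o,\cdot)$ away from $o$, we have $e^{-\kappa}\geq c\,\G(o,\beta^no)$. On the curve $\gamma_0$, whose length is fixed, Harnack's inequality bounds $\phi_-$ by a uniform multiple of the Green function of $\hat\Sigma$ with pole at $o$. By the maximum principle the same holds on all positive levels. Hence
$$e^{-\kappa}\leq C\sum_{h\in G_{n,p},\ \omega(h)=1}\G(o,ho).$$
By (G1), as $p\to\infty$ this tends to the corresponding sum over $F_n$. For large $n$ the reduced words $h=\gamma^{i_0}\beta^{\pm n}\gamma^{i_1}\cdots\beta^{\pm n}\gamma^{i_q}$ are uniform quasi-geodesics. By (G1) and (G2),
$$\G(o,ho)\leq\big(C\G(o,\beta^no)\big)^q\,e^{-c(|i_0|+\dots+|i_q|)}\qquad(q\geq1).$$
The sum is therefore at most $C\G(o,\beta^no)$, which proves \eqref{kappa}.
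\end{proof}

\section{Proof of Theorem \ref{inverse}}\label{s.inverse}

We use the hyperbolic metrics in the two conformal classes. The map $h$ identifies the fundamental groups and the circles at infinity. The attracting and repelling fixed points of $\beta$ are denoted $\beta^\pm$.

\subsection{The Na\"im kernel}

Let $\mathcal H$ be a half-plane with open ideal arc $I$ and inner normal $\nu$. Put
$$\langle u,v\rangle=\int_{\partial\mathcal H}(u\,\partial_\nu v-v\,\partial_\nu u).$$
Let $u$ be a solution near $\overline{\mathcal H}$ that vanishes on a neighborhood of $\overline I$. By (G1) and (G4), Green's formula $u(x)=\langle u,\G(x,\cdot)\rangle$ holds on $\mathcal H$. By (G2), (G3) and dominated convergence, $u$ has a \emph{normal derivative}
$$\mathsf Nu(\xi):=\lim_{x\to\xi}\frac{u(x)}{\G(x,o)}=\langle u,k_\xi\rangle,\qquad\xi\in I.$$
In the same way $\G(x,y)/(\G(x,o)\G(o,y))$ extends continuously to pairs of distinct ideal points. Its value there is the Na\"im kernel
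$$\Theta(\xi,\zeta)=\langle k_\zeta,k_\xi\rangle>0,\qquad\xi\in I,\quad\zeta\notin\overline I.$$
Define $c(\beta,\xi)$ by $k_\xi\circ\beta=c(\beta,\xi)k_{\beta^{-1}\xi}$. Then $c(\beta,\beta^-)=e^{-\ell(\beta)}$, and
\begin{equation}\label{cocycle}
\Theta(\xi,\zeta)=c(\beta,\xi)\,c(\beta,\zeta)\,\Theta(\beta^{-1}\xi,\beta^{-1}\zeta).
\end{equation}

\begin{lemm}\label{naim}
After each function $k_\xi$ of $L_1$ is multiplied by a positive constant, the two operators have the same pairings $\Theta$ and the same $c$. In particular all Green periods agree.
\end{lemm}

\begin{proof}
If $\beta o\to\xi$ and $\beta^-\to\zeta\neq\xi$, then $e^{-\ell(\beta)}/\G(o,\beta o)\to\Theta(\xi,\zeta)$. Let $\alpha,\beta$ have distinct fixed points. Since $\G(o,\alpha^n\beta^no)=\G(\alpha^{-n}o,\beta^no)$, we obtain
$$e^{\ell(\alpha^n)+\ell(\beta^n)-\ell(\alpha^n\beta^n)}\longrightarrow\frac{\Theta(\alpha^+,\beta^-)\,\Theta(\alpha^-,\beta^+)}{\Theta(\alpha^+,\alpha^-)\,\Theta(\beta^+,\beta^-)}.$$
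If $\alpha$ and $\beta$ cross the given curve, so does $\alpha^n\beta^n$ for large $n$. The axes of such elements are dense, so $\Theta_1$ and $\Theta_2$ have the same cross-ratios. Hence $\Theta_1/\Theta_2=r(\xi)r(\zeta)$ for a positive function $r$. Divide $k_\xi$ by $r(\xi)$. Formula \eqref{cocycle}, applied to three points, determines $c$.
\end{proof}

\subsection{Traces}

We first prove a unique continuation property at infinity by counting nodal lines.

\begin{lemm}\label{ucp}
Let $u$ be a complex solution on $\H^2$ with $u\circ\beta=\lambda u$, where $\beta\neq1$ and $\lambda\neq0$. Suppose that $u$ and $\mathsf Nu$ vanish on an arc of $S^1\setminus\{\beta^\pm\}$ from $\beta^-$ to $\beta^+$. Then $u=0$.
\end{lemm}

\begin{proof}
Use coordinates $(s,y)\in\R\times(0,\pi)$ in which the metric is $(ds^2+dy^2)/\sin^2y$, the arc is $y=0$, and $\beta$ translates $s$ by $|\beta|$. Choose $\Lambda$ with $e^{\Lambda|\beta|}>\max(|\lambda|,|\lambda|^{-1})$. Let $\varphi>0$ be the first eigenfunction of $L$. Since $s$ is harmonic and $|\nabla s|=\sin y$, the functions $\varphi e^{\pm\Lambda s}$ are supersolutions on a thin strip $F=\{y<3y_1\}$.

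Let $\G_F$ be the Dirichlet Green function of $F$. These barriers and (G4) show that
$$v_x=\sum_{n\in\Z}\lambda^{-n}\G_F(\beta^n\,\cdot\,,x)$$
converges and vanishes on $y=0$. It satisfies $v_x\circ\beta=\lambda v_x$. Fix points $\xi_1<\dots<\xi_{2N}$ in one period of the arc. Each function $x\mapsto\mathsf Nv_x(\xi_j)$ is a solution on $F$. By (G3) it is unbounded as $x\to\xi_j$, and it is bounded near the other $\xi_i$. So these functions are linearly independent, and by unique continuation they are independent on $\{2y_1<y<3y_1\}$. Thus some combination $v$ of the $v_x$, with poles in that band, satisfies
$$\mathsf Nv(\xi_j)=(-1)^j\ \ (j\leq N),\qquad\mathsf Nv(\xi_j)=(-1)^ji\ \ (j>N).$$

Suppose $u\neq0$. If $\lambda$ is real, take $u$ and $v$ real and use only the first $N$ points. Otherwise no function $\Re(e^{i\phi}u)$ vanishes identically. Let $w=\Re(u+tv)$ with $t>0$ small. On each period, $w$ is a multiple of a solution close to a fixed compact family of nonzero solutions. By \cite{HS}, the length of its nodal set in the band $\{y_1/2\leq y\leq y_1\}$ is at most a constant $C_1$ per period. The constant $C_1$ does not depend on $N$, although $t$ does.

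On the other hand $\mathsf Nw=t\Re\mathsf Nv$. In the $n$-th period, on one of the two groups of $N$ points, $\mathsf Nw$ alternates in sign with a size comparable to $|\lambda|^n$. So $w$ has that sign on a short vertical segment ending at each of these points, and at the top of the segment $|w|\geq c|\lambda|^n$, with $c$ independent of $n$. Compare $w$ with $\varphi\cosh\Lambda(s-s_0)$ on the nodal domain of such a segment, where $s_0$ is its abscissa. The domain must reach the line $y=y_1$ within $|s-s_0|\leq D$, with $D$ independent of $n$.

Paths of opposite signs are disjoint. So over $n$ periods, enlarged by $D$ at each end, $w$ changes sign at least $n(N-1)$ times on each horizontal line of the band. For $N$ large this contradicts the bound $C_1$ as $n\to\infty$.
\end{proof}

Given $\beta\neq1$, choose $\mathcal H$ with $\beta^+\in I$ and $\beta^-\notin\overline I$, using the same arc $I$ for both operators. Then $\beta\overline I\subset I$. Regard an element $f$ of $L^2(\partial\mathcal H)^2$ as Cauchy data, and define $\mathcal T_\beta f$ to be the Cauchy data of the solution $x\mapsto\langle f,\G(\beta x,\cdot)\rangle$. By (G1), the kernel of $\mathcal T_\beta$ and all its derivatives decay exponentially in both variables. So $\mathcal T_\beta$ is of trace class, and
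\begin{equation}\label{trace}
\Tr\mathcal T_\beta=\int_{\partial\mathcal H}(\partial_{\nu_y}-\partial_{\nu_x})\,\G(\beta x,y)\big|_{y=x}.
\end{equation}

\begin{prop}\label{traces}
The operators $L_1$ and $L_2$ give the same $\Tr\mathcal T_\beta$.
\end{prop}

\begin{proof}
For $\zeta\notin\overline I$ we have $\mathcal T_\beta k_\zeta=k_\zeta\circ\beta$. So, for $\xi\in I$, the numbers
$$\langle\mathcal T_\beta^nk_\zeta,k_\xi\rangle=c(\beta^n,\zeta)\,\Theta(\xi,\beta^{-n}\zeta)$$
are the same for both operators. Let $\pi_\lambda$ be the spectral projection of $\mathcal T_\beta$ at $\lambda\neq0$. Taking residues of the generating function shows that the kernel $\langle\pi_\lambda k_\zeta,k_\xi\rangle$ is also the same. By Lidskii's theorem it suffices to prove that the rank of this kernel equals the rank of $\pi_\lambda$.

The Cauchy data annihilated by all $k_\xi$, $\xi\in I$, form an invariant subspace. If it met the range of $\pi_\lambda$ nontrivially, it would contain an eigenvector. That eigenvector is the Cauchy data of a solution $u$ with $u\circ\beta=\lambda u$. The solution extends to $\H^2$ by equivariance, and $u$ and $\mathsf Nu$ vanish off $\beta^-$. This contradicts Lemma \ref{ucp}. So the $k_\xi$ separate the range of $\pi_\lambda$.

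The transpose of $\mathcal T_\beta$ for $\langle\cdot,\cdot\rangle$ is the analogous operator for $\beta^{-1}$ and the opposite half-plane. The same argument applied to it shows that the $\pi_\lambda k_\zeta$ span the range of $\pi_\lambda$.
\end{proof}

\subsection{Twisted Green functions}

Let $\chi:\pi_1(\Sigma)\to\C^*$ be a character. Let $\G_\chi$ be the kernel of $L^{-1}$ on functions with $f\circ\beta=\chi(\beta)f$. It is meromorphic in $\chi$, and for unitary $\chi$ it equals $\sum_\beta\chi(\beta)^{-1}\G(\beta x,y)$. The difference $\G_\chi(x,y)-\G_\chi(y,x)$ is smooth near the diagonal, and
$$J_\chi=*\,d_x\big(\G_\chi(x,y)-\G_\chi(y,x)\big)\big|_{y=x}$$
is a closed one-form on $\Sigma$. Note that $J_{\chi^{-1}}=-J_\chi$.

For unitary $\chi$, the form $J_\chi$ is a sum over $\beta\neq1$ of the closed forms $*(d_x-d_y)\G(\beta x,y)|_{y=x}$, with coefficients $\chi(\beta)^{-1}$. Let $\sigma$ be a closed one-form, and unfold each conjugacy class to the annulus of its primitive root $\beta_0$. By \eqref{trace} and (G1),
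$$\int_\Sigma J_\chi\wedge\sigma=\pm\sum_{[\beta]\neq1}\chi(\beta)^{-1}\,\Tr\mathcal T_\beta\int_{\beta_0}\sigma,$$
with a universal sign. By Proposition \ref{traces} and analytic continuation:
\begin{equation}\label{sameJ}
\text{the cohomology class }[J_\chi]\text{ is the same for }L_1\text{ and }L_2.
\end{equation}

Let $\G^0_\chi$ and $J^0_\chi$ be the same objects for $V=0$. Put
$$m_\chi(x)=\lim_{y\to x}\Big(\G^0_\chi(x,y)+\frac1{2\pi}\log d(x,y)\Big),$$
$$\Psi(\chi)={\det}_2(1+V\G^0_\chi)\,\exp\int_\Sigma Vm_\chi.$$
Vary $\chi$ in the direction of a harmonic form $\sigma$. After a gauge transformation, $\dot L=-2\sigma\cdot\nabla$. The operator $\dot\G^0=-\G^0\dot L\G^0$ is of trace class, and $\Tr(V\dot\G^0)=\int V\dot m$. Hence
\begin{equation}\label{dlog}
\begin{split}
d\log\Psi(\sigma)&=\Tr\big((1+V\G^0)^{-1}V\dot\G^0\big)=\Tr\big(\dot L(\G_\chi-\G^0_\chi)\big)\\
&=\pm\int_\Sigma\sigma\wedge(J_\chi-J^0_\chi).
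\end{split}
\end{equation}

\subsection{Large characters}

Let $\alpha_0$ be a holomorphic one-form with simple zeros $p_j$. Let $t\to\infty$ along a sequence for which the integrals of $t\Im\alpha_0$, over closed curves and over paths between zeros, tend to $0$ modulo $2\pi$. Such sequences exist by Dirichlet's theorem, and they can be chosen for two complex structures at once. Let $a,b$ be holomorphic one-forms that are not orthogonal to $\alpha_0$. Consider the characters
$$\chi=\exp\int\big(t\Re\alpha_0+s(a+\overline b)\big).$$

\begin{prop}\label{asymp}
For every small fixed $s>0$, the kernels $\G_\chi$ and $\G^0_\chi$ exist for large $t$, and
\begin{itemize}
\item[(i)] $\log|\Psi(\chi)|=\int_\Sigma V\big(c_0-\frac1{2\pi}\log|t\alpha_0|\big)+o(1)$, with $c_0$ a universal constant;
\item[(ii)] $[J_\chi]=-\frac t\pi[*\Re\alpha_0]+o(t)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\alpha=t\alpha_0+s(a+b)$, $\Phi=\int\alpha$ and $E=e^{\Phi-\overline\Phi}$. The characters $\chi_1=\chi e^{-\int\alpha}$ and $\chi_2=\chi e^{-\int\overline\alpha}$ are unitary. They converge to the nontrivial characters $\exp\int s(\overline b-b)$ and $\exp\int s(a-\overline a)$. With $f=e^\Phi u$, the equation $-\Delta f=e^\Phi q$ becomes
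$$\overline\partial u=\overline Ev,\qquad\partial v=\tfrac i2Eq\,dA,$$
where $u$ is twisted by $\chi_1$, and $v$ is a $(0,1)$-form twisted by $\chi_2$.

The second equation has a solution operator $v=K_2Eq$. Its kernel $\mathcal K$ consists of the antiholomorphic forms twisted by $\chi_2$. The first equation is solvable exactly when $\overline Ev$ annihilates the space $\mathcal K'$ of holomorphic forms twisted by $\chi_1^{-1}$, and then $u=K_1\overline Ev$. The kernels of $K_1$ and $K_2$ are $1/\pi(x-y)$ and $-1/4\pi(\overline x-\overline y)$ plus uniformly smooth terms. Both $\mathcal K$ and $\mathcal K'$ have dimension one less than the genus.

\medskip
{\bf Claim:} The pairing $\mathcal M(v,v')=\int\overline Ev\wedge v'$ on $\mathcal K\times\mathcal K'$ is nondegenerate, and $\|\mathcal M^{-1}\|\leq Ct$.
\medskip

By stationary phase, $t\mathcal M$ converges, up to a factor of constant modulus, to
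$$\sum_j e_j\,\frac{v(p_j)\,v'(p_j)}{|\alpha_0'(p_j)|},$$
where the phases $e_j$ tend to $1$ as $s\to0$. As $s\to0$, the space $\mathcal K'$ tends to the hyperplane $b^\perp$ of holomorphic forms, and $\mathcal K$ tends to the conjugate of $a^\perp$. This is seen by integrating the twisted equations. The limiting Hermitian form $\sum_j|v'(p_j)|^2/|\alpha_0'(p_j)|$ has null space $\C\alpha_0$, which is transverse to both hyperplanes. This proves the claim. Its bound is uniform for nearby $a,b$. It also holds for $\overline\chi$, $\chi^{-1}$ and $\overline\chi^{-1}$, which have the same form.

With bases $v_j$ of $\mathcal K$ and $v_k'$ of $\mathcal K'$, we get
\begin{equation}\label{formula}
e^{-\Phi}\G^0_\chi e^\Phi=K_1\overline EK_2E-\sum_{j,k}(\mathcal M^{-1})_{jk}\,(K_1\overline Ev_j)\otimes(EK_2^{T}\overline Ev_k').
\end{equation}
Cut off at distance $t^{-1/2}$ from the $p_j$, and integrate by parts outside. Using $L^{4/3}\subset H^{-1}$, we find $\|\overline Ev\|_{H^{-1}}\leq Ct^{-3/4}$ for smooth $v$. So the two factors in each term of the sum have $L^2$ norm $O(t^{-3/4})$, and the sum has trace norm $O(t^{-1/2})$.

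The operators $K_1,K_2$ belong to the Schatten class $S_4$, and $\overline E\to0$ weakly. So the first term of \eqref{formula} tends to zero in Hilbert--Schmidt norm. Hence $\G_\chi$ exists and $\det_2(1+V\G^0_\chi)\to1$.

We now compute $m_\chi$. The first term has kernel
$$\int K_1(x,w)K_2(w,y)\overline E(w)E(y)\,dw.$$
Fix $x\neq p_j$. The part of this integral outside a disk of radius $r$ about $x$ tends to zero as $t\to\infty$. Inside, replacing $K_1,K_2$ by their singular parts costs $O(r)$. In the coordinate $\Phi$, what remains is
$$\frac1{4\pi^2}\int\frac{e^{-2i\Im(w-y)}}{(x-w)(\overline y-\overline w)}\,dw$$
over regions that exhaust $\C$. As $y\to x$ this equals $-\frac1{2\pi}\log|x-y|+c_0+o(1)$. So the first term contributes $c_0-\frac1{2\pi}\log|t\alpha_0(x)|+o(1)$ to $m_\chi(x)$. The same splitting, with $r$ comparable to $|\alpha_0(x)|$, bounds the error by $C(1+|\log|\alpha_0(x)||)$. Dominated convergence gives (i).

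For (ii), write $\G^0_\chi=-\frac1{2\pi}\log|x-y|+H(x,y)$ in a conformal coordinate. The kernel of $\overline\partial_x\G^0_\chi$ is $e^{\overline\Phi(x)-\overline\Phi(y)}$ times the sum of $K_2(x,y)$ and a term of finite rank. On the diagonal, the latter has $L^2$ norm $O(t^{1/4})$. Hence $\overline\partial_xH=-\overline\alpha/4\pi+O(t^{1/4})$ on the diagonal. Applying this also to $\overline\chi$, $\chi^{-1}$ and $\overline\chi^{-1}$ gives
$$J^0_\chi=*(d_x-d_y)H=-\tfrac1\pi*\Re\alpha+O(t^{1/4}).$$
Finally, the proof of (i) shows that $\log\Psi$ is holomorphic and $O(\log t)$ on a ball of fixed size about $\chi$. By \eqref{dlog} and Cauchy's estimate, $[J_\chi]-[J^0_\chi]=O(\log t)$.
\end{proof}

\subsection{End of the proof}

Pass to corresponding cyclic covers of degree three. Lemma \ref{naim}, and hence \eqref{sameJ}, holds for them. A hyperelliptic surface has no free automorphism of order three, so these covers are not hyperelliptic. It suffices to prove the theorem for them: homotopic conformal maps coincide, so $\psi$ will descend.

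A dense set of classes in $H^1(\Sigma,\R)$ are real parts of forms with simple zeros for both complex structures. By \eqref{sameJ} and Proposition \ref{asymp}(ii), the two Hodge star operators agree on $H^1$. By Torelli's theorem, there is a biholomorphism $\psi:\Sigma_1\to\Sigma_2$ with $\psi^*=\pm h^*$ on $H^1$. Identify the surfaces by $\psi$. Since $J_{\chi^{-1}}=-J_\chi$, statement \eqref{sameJ} remains true.

By \eqref{dlog}, the quotient $\Psi_1/\Psi_2$ is constant. Put $W=V_1-V_2$. Proposition \ref{asymp}(i) shows that $\int W=0$ and that
$$\alpha\longmapsto\int_\Sigma W\log|\alpha|$$
is constant on the nonzero holomorphic one-forms. Write $|\alpha(x)|=|\langle e(x),\alpha\rangle|$, where $e(x)$ is evaluation at $x$. Away from the origin, the Fourier transform of $\log|\langle e,\cdot\rangle|$ is a nonzero multiple of $|\zeta|^{-2}$ times the area measure on the complex line through $e$. So the push-forward of $W\,dA$ by the canonical map is zero. That map is injective, and therefore $W=0$.

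It remains to show that $\psi$ is homotopic to $h$. The mapping class of $\psi h^{-1}$ preserves $\ell_2$, by Lemma \ref{naim}. By (G1) and Harnack's inequality, $\ell_2$ is comparable to hyperbolic length. So the mapping classes that preserve $\ell_2$ form a finite group. By \cite{Ke} it is a group of automorphisms of some Riemann surface, and it contains a free automorphism of order three. An automorphism that acts by $\pm1$ on homology is the identity or a hyperelliptic involution, and the latter is excluded. This proves Theorem \ref{inverse}.\qed

\section{Congruence of least area surfaces}\label{s.cong}

Let $S$ be admissible, and put $\Sigma^i=\Sigma_{g_i}(S)$. By Proposition \ref{periods} and Theorem \ref{inverse}, there is a conformal map $\psi:\Sigma^2\to\Sigma^1$, in the homotopy class given by $S$, that preserves $V\,dA$. We identify the surfaces by $\psi$. Then
$$\hat g=\tfrac12V_i\,g_i|_{\Sigma^i}$$
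is the same metric for $i=1,2$. It is negatively curved by Lemma \ref{near}. Both Jacobi equations read $\hat\Delta f=2f$. All of this also applies to $J$-surfaces.

\begin{lemm}\label{gauge}
Let $S$ be prepared, and let $u^1,u^2$ be the functions of Lemma \ref{graph} for the lowest surfaces of a $J$-surface. Far from the ends of $J$, the map $\psi$ of the $J$-surface, read on $\hat\Sigma$ through the two graphs, is $\exp Y$. The vector field $Y$ and its derivatives are bounded by $C_S(u^1+u^2)$.
\end{lemm}

\begin{proof}
The map is an isometry between two metrics that differ from $\hat g$ by $O(u^1+u^2)$. The piece $P$ contains two simple closed curves that cross once. In negative curvature their geodesic representatives are unique and nondegenerate. So the crossing point and the two directions there move by $O(u^1+u^2)$. An isometry is determined by its value on one frame.
\end{proof}

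\begin{prop}\label{cong}
The map $\psi$ is an isometry for the induced metrics. Extended to the normal vectors, it preserves the second fundamental forms and the ambient curvature tensors.
\end{prop}

\begin{proof}
Take $S$ prepared. Pass to an $11$-fold cyclic cover in which $\gamma$ has $11$ homologically independent lifts, and form the chains $T_m$ from this cover. Let $m\to\infty$ along a subsequence, and then go to infinity along the chain. Normalize by the value of $u^1+u^2$. By Lemmas \ref{tail} and \ref{gauge}, we obtain limits
$$(u^1,u^2,Y)\longrightarrow(c_1\phi_-,\,c_2\phi_-,\,Y),\qquad c_i\geq0,\quad c_1+c_2=1.$$

Let $\mathcal E$ be the span of the translates of $\phi_-$, on the universal cover, by the group of $S$. Since $\kappa>0$, these translates have $11$ different characters. So $\dim\mathcal E\geq11$. A linear identity that is invariant under the group of $S$ and holds for $\phi_-$ holds on all of $\mathcal E$.

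Under the normal variation $fN$, the shape operators and the metrics $\frac12V_ig_i$ vary by
\begin{align}
\dot A_i(f)&=-\mathrm{Hess}_{g_i}f-f\big(A_i^2+R_i(\cdot,N)N\big),\label{Adot}\\
\dot{\hat g}_i(f)&=2f\,\hat g(A_i\cdot,\cdot)+\big(\langle A_i,\hat\nabla^2f\rangle+D_if\big)\hat g,\notag
\end{align}
where $D_i$ is an operator of first order.

\medskip
{\bf Claim:} $\mu:=c_1A_1-c_2A_2=0$, and $Y=0$.
\medskip

The maps $\psi$ of the $T_m$ are isometries for $\hat g$. So for each $f\in\mathcal E$ there is a vector field $Y_f$, linear in $f$, such that
\begin{equation}\label{lin}
\mathcal L_{Y_f}\hat g=2f\mu+\big(\langle\mu,\hat\nabla^2f\rangle+Df\big)\hat g,
\end{equation}
with $D$ of first order. Fix a point $x$. For a Jacobi field, vanishing to order four at $x$ is seven linear conditions. The vanishing of the $1$-jet of $Y_f$ at $x$ is then three more. So some $f\neq0$ in $\mathcal E$ satisfies all of them. In a conformal coordinate $w$ centered at $x$, its leading term is $\Re(cw^n)$ with $c\neq0$ and $n\geq4$. By \eqref{lin} and the prolongation of the Killing equation, $Y_f=O(|w|^{n-1})$.

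Take the variation of the Gauss curvature $\hat K$ in \eqref{lin}. The left side gives $Y_f\cdot\hat\nabla\hat K=O(|w|^{n-1})$. Since $\hat\Delta f=2f$, the right side gives
$$-\langle\hat\nabla\mu,\hat\nabla^3f\rangle+O(|w|^{n-2}).$$
The leading term, of degree $n-3\geq1$, must vanish identically. So the traceless symmetric part of $\hat\nabla\mu$ vanishes at $x$.

As $x$ is arbitrary, the traceless tensor $\mu$ is the real part of a holomorphic section of the square of the tangent bundle. This bundle has negative degree, so $\mu=0$. Now \eqref{lin} says that $Y$ is a holomorphic vector field. It is twisted by a character, as $\phi_-$ is, because $\hat\Sigma$ has no Killing fields. So $Y=0$ for the same reason. This proves the claim.

\medskip
Apply the claim to each $T_m$ in place of $S$. It gives a relation $c_1^mA_1=c_2^mA_2$ on $T_m$. Pass to a subsequence with $c_i^m\to c_i'$. The limiting relation holds on $S$, and we may linearize it as before. Since $Y=0$,
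\begin{equation}\label{second}
c_1'A_1=c_2'A_2,\qquad c_1'c_1\dot A_1(f)=c_2'c_2\dot A_2(f)\quad\text{for }f\in\mathcal E.
\end{equation}

Suppose first that $A_2\not\equiv0$. Then $c_i'=c_i$. Choose $f\neq0$ in $\mathcal E$ vanishing to order at least two at $x$. The leading term of $\dot A_i(f)$ is $-\frac12V_i\hat\nabla^2f$, so \eqref{second} gives $c_1^2V_1=c_2^2V_2$ at $x$. Thus the induced metrics are homothetic. They have the same area by \eqref{hyp}, so they are equal and $c_1=c_2$. Hence $A_1=A_2$.

By \eqref{Adot} and \eqref{second} with $f=\phi_-$, the tensors $R_i(\cdot,N)N$ agree. The other components of the curvature agree by the Gauss and Codazzi equations.

If $A_2\equiv0$, then $\Sigma_{g_2}(T_m)$ is not totally geodesic. Otherwise it would share two crossing closed geodesics with $\Sigma^2$, and the two planes would coincide. So the proposition holds for $T_m$. It follows for $S$ by Lemmas \ref{graph} and \ref{gauge}.
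\end{proof}

\section{Proof of Theorem \ref{main}}\label{s.main}

Let $\mathcal F_i$ be the bundle of oriented orthonormal frames of $(\H^3,g_i)$. The solder form and the Levi-Civita connection give a parallelism $\varpi_i:T\mathcal F_i\to\R^3\oplus\mathfrak{so}(3)$. We give $\mathcal F_i$ the metric that makes $\varpi_i$ orthonormal.

For an admissible surface, Proposition \ref{cong} gives a map $F$ from the frames based on the plane $\Sigma^2$ to the frames based on $\Sigma^1$. It preserves the parallelism along the planes. Extend $F$ to a neighborhood of $\Sigma^2$ by parallel transport along normal geodesics. The curvature tensors agree on the planes, so the structure equations give
\begin{equation}\label{extension}
F^*\varpi_1=\varpi_2+O\big(d(\cdot,\Sigma^2)^2\big).
\end{equation}
In this section the constants depend only on $g_1$ and $g_2$, unless a subscript says otherwise.

Let $\delta>0$ be small, and take a fan with $\varepsilon=\delta^2$. Let $\Sigma_\theta$ be the plane $\Sigma_{g_2}(S_\theta)$, and let $F_\theta$ be its map. Fix $o\in\tilde\gamma$, and put $\rho(x)=\delta e^{d(o,x)}$, with $d$ the hyperbolic distance. By Lemma \ref{near}(i), the planes $\Sigma_\theta$ and $\Sigma_{\theta-\delta}$ are $C\rho^{0.9}$-close wherever $\rho\leq c$. Their maps are much closer:

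\begin{lemm}\label{consistent}
On frames based within $C\rho^{0.9}$ of $\Sigma_\theta$, at points where $\rho\leq c$, the distance between $F_\theta$ and $F_{\theta-\delta}$ is $O(\rho^{1.8})$.
\end{lemm}

\begin{proof}
For each surface of the fan, choose $\beta$ whose axis in $\Sigma_\theta$ crosses that of $\gamma$ near $o$, at an angle of at least $\pi/4$. Let $|\beta|$ be its length in $\Sigma_\theta$. Cut the piece $Q_\theta$ from the cover $G_{n,p}$ of Proposition \ref{periods}, with $n$ and then $p$ large. By \eqref{kappa} and Lemma \ref{near}(iii),
\begin{equation}\label{fast}
\kappa\geq1.4\,n|\beta|.
\end{equation}
In this cover, lifts of $\gamma$ on consecutive levels are at least $n|\beta|-o(n)$ apart. So the point at distance $r$ from the crossing, along the axis of $\beta$, is at distance at least $0.9r-C$ from every lift of $\gamma$ of level $0$.

Consider the concatenation
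$$T=Q_{\theta+\delta}\,Q_\theta^m\,Q_{\theta-\delta}^m\,Q_{\theta-2\delta},$$
with $m$ large. It is a $J$-surface, with $\vartheta=\delta$, both for the cover of $S_\theta$ and for the cover of $S_{\theta-\delta}$. Lift it so that the junction between the two chains is $\tilde\gamma$. Let $\Sigma'$ be its plane for $g_2$, and let $F'$ be its map. By symmetry and \eqref{extension}, it suffices to compare $F'$ with $F_\theta$ on $\Sigma'$.

Take a unit speed geodesic of $\Sigma_\theta$ along which $\Sigma'$ is a small graph, of size $\mathsf u(r)$ in $C^3$. Lift the corresponding curve of $\Sigma'$ to a curve $\phi(r)$ of adapted frames, whose $\varpi_2$-velocity is close to a unit translation. By \eqref{extension}, the curves $F'\phi$ and $F_\theta\phi$ in $\mathcal F_1$ have $\varpi_1$-velocities that differ by $O(\mathsf u^2)$.

For the hyperbolic metric, the flow of a unit translation changes distances in the frame bundle at rate at most $1$. Near $F'\phi$, the curvature of $g_1$ is close to the curvature of $g_2$ at $\phi$, and hence close to the hyperbolic one. So the distance $e(r)$ between the two curves satisfies
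\begin{equation}\label{ode}
|e'|\leq1.2\,e+C\mathsf u^2
\end{equation}
as long as $e$ and $\mathsf u$ are small.

First follow the axis of $\beta$ from the junction to the middle of the chain $Q_\theta^m$. The limit sets of $T$ and $S_\theta$ differ only behind the lifts of the ends of this chain, and there by an angle $O(\delta)$. Seen from the point with parameter $r$, they are therefore $C\delta e^{-0.85r}$-close. By Lemma \ref{near}(i),
$$\mathsf u(r)\leq C\delta^{0.9}e^{-0.75r}.$$
At the middle of the chain, \eqref{decay}, \eqref{fast} and Lemma \ref{gauge} give $e(r)\leq e^{-1.3r}$ once $m$ is large. Integrating \eqref{ode} back to the junction, we get $e(0)\leq C\delta^{1.8}$.

Now follow any geodesic of $\Sigma_\theta$ that starts at the crossing point. Along it $\mathsf u\leq C\rho^{0.9}$, and $\log\rho$ grows at rate at least $0.9$, up to an additive constant. Since $1.8\cdot0.9>1.2$, integrating \eqref{ode} forward gives $e\leq C\rho^{1.8}$ as long as $\rho\leq c$.
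\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a radius $R$, and then a small number $\rho_0>0$. Let $\Pi_0$ be the hyperbolic plane tangent to the lift of $S_0$ at $o$. Let $x_0\in\Pi_0$ be a point with $\rho(x_0)=\rho_0$ on the geodesic through $o$ orthogonal to $\tilde\gamma$.

Seen from $x_0$, the limit set of $S_{j\delta}$ is $O(\varepsilon/\delta)$-close to the circle that bounds $R_{j\delta}\Pi_0$. As $\delta\to0$, these circles converge to a pencil of mutually tangent circles, with spacing comparable to $\rho_0$. By Lemma \ref{near}(ii), for small $\delta$ the planes $\Sigma_{j\delta}$ with $|j|\leq C_R/\rho_0$ are disjoint in $B_R(x_0)$. They cut this ball into slabs of width at most $C_R\rho_0^{0.9}$.

On the frames over the slab between $\Sigma_{j\delta}$ and $\Sigma_{(j+1)\delta}$, define $F=F_{j\delta}$. By \eqref{extension}, $F^*\varpi_1=\varpi_2+O_R(\rho_0^{1.8})$ over each slab. By Lemma \ref{consistent}, the jump of $F$ across each plane is $O_R(\rho_0^{1.8})$.

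The planes are nearly tangent to a foliation of the ball by hyperbolic planes. A short geodesic segment that makes an angle at most $\pi/4$ with the normal of this foliation meets each of them at most once. Along such a segment the jumps add up to $O_R(\rho_0^{0.8})$.

Move $x_0$ and its image into a fixed compact set by elements of $\Gamma$, and let $\rho_0\to0$. The directions of these segments span, so the maps subconverge. The limit commutes with $SO(3)$ and takes parallel frames along these segments to parallel frames along geodesics of the same speed. So it is smooth, satisfies $F^*\varpi_1=\varpi_2$, and is induced by a local isometry of the ball. Letting $R\to\infty$, we obtain a local isometry
$$F:(\H^3,g_2)\longrightarrow(\H^3,g_1).$$
It is an isometry, since the domain is complete and the target is simply connected.

In particular the curvature of $g_1$ is close to $-1$. The planes $\Sigma_{g_1}(S_\theta)$ have small second fundamental form, so the maps $\psi:\Sigma_\theta\to\H^3$ are uniform quasi-isometric embeddings. They are equivariant, so they restrict to the identity on the limit sets. By the Morse lemma they move points a uniformly bounded distance. We may therefore repeat the limit above using the same element of $\Gamma$ in the domain and in the target. The resulting isometry $F$ is at bounded distance from the identity.

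For $\beta\in\Gamma$, the map $F\beta F^{-1}\beta^{-1}$ is an isometry of the negatively curved space $(\H^3,g_1)$ with bounded displacement, so it is the identity. Thus $F$ commutes with $\Gamma$. It descends to an isometry $(M,g_0)\to(M,g)$ homotopic to the identity.
\end{proof}

\end{document}
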